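\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools,geometry}
\usepackage[hidelinks]{hyperref}

\title{Polish groups, sequences and Property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\inv}{^{-1}}
\newcommand{\sdiff}{\mathbin{\triangle}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclarePairedDelimiter\set{\{}{\}}
\DeclarePairedDelimiter\norm{\|}{\|}
\DeclarePairedDelimiter\ip{\langle}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
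\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that a Polish group has Kazhdan's Property~(T) if and only if every sequence of continuous positive definite functions converging pointwise to $1$ converges uniformly. This extends the Connes--Weiss theorem to all Polish groups, gives a Delorme--Guichardet theorem for them in terms of Hilbert $C^*$-modules, and gives a Glasner--Weiss theorem for closed permutation groups. It also proves Property~(T) for every Polish group with Rosendal's property $(\mathrm{OB}_m)$, a class which contains the Roelcke precompact groups and the automorphism groups of all separable saturated structures.

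More generally, we prove that a class of unitary representations of a Polish group that is closed under sums, subrepresentations and sequential limits is closed under weak containment. The main ingredient is a minimax theorem for non-compact spaces. We also answer two questions of Ibarluc\'ia and one of Austin. In particular, (FH) does not imply (T) for closed subgroups of $S_\infty$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The definition of Property~(T) asks for a compact set. In a Polish group that is not locally compact, compact sets are nowhere dense and no countable family of them is cofinal. This causes two difficulties. To prove Property~(T), one has to build a suitable compact set by hand. And when Property~(T) fails, the definition provides only a net of almost invariant vectors, whereas the classical constructions of the theory need a sequence. The purpose of this paper is to remove both difficulties, for all Polish groups.

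\subsection*{Background}
For second countable locally compact groups, Property~(T) has many equivalent forms. They involve positive definite functions (Akemann and Walter \cite{AW}), the fixed point property (FH) for Hilbert spaces (Delorme and Guichardet), strong ergodicity (Connes and Weiss \cite{CW}), and simplices of invariant measures (Glasner and Weiss \cite{GW}); see the book \cite{BHV}. In each case, the proof that the condition implies Property~(T) uses $\sigma$-compactness. This is not only a matter of technique. Pestov \cite{Pes} found Polish groups, such as $L^0([0,1],\mathbb T)$, that have (FH) but not (T).

On the positive side, Property~(T) was established for the unitary group of $\ell^2$ by Bekka \cite{Bek}, and for oligomorphic groups by Tsankov \cite{Tsa} and Evans and Tsankov \cite{ET}. Ibarluc\'ia \cite{Iba21} then proved it for every Roelcke precompact Polish group, that is, for the automorphism groups of $\aleph_0$-categorical metric structures. His proof constructs a Kazhdan set by means of stability theory. He asked whether $L^0([0,1],G)\rtimes\Aut(\lambda)$, where $\lambda$ is Lebesgue measure, is Kazhdan for every Polish Kazhdan group $G$.

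More recently, Ibarluc\'ia \cite{Iba26} extended the Glasner--Weiss theorem to transitive closed permutation groups whose point stabilizers have relative Property~(T). This partially answered a question of Austin \cite{Aus}, who had asked whether the simplex of invariant measures associated with a permutation group can be neither Bauer nor Poulsen. It is also recorded in \cite{Iba26} as an open question whether (FH) implies (T) for non-Archimedean Polish groups.

\subsection*{Results and examples}
Our main result, proved in Section~\ref{sec:T}, is the following.

\begin{theorem*}
For a Polish group $G$, the following are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G$ has Property~(T).
\item Every sequence of continuous positive definite functions on $G$ that converges pointwise to $1$ converges uniformly.
\item There is $\epsilon>0$ such that, for every identity neighborhood $U$, there is a finite set $F$ for which $(U\cup F,\epsilon)$ is a Kazhdan pair.
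\item Every continuous affine action of $G$ with unitary linear part on a Hilbert $C^*$-module has a fixed point.
\item Every ergodic probability measure-preserving action of $G$ is strongly ergodic.
\end{enumerate}
\end{theorem*}

Conditions (b)--(e) do not mention compact sets, and the content of the theorem is that each of them produces one. For abstract groups, the analogue of (b) has recently been considered by Schneider \cite{Sch} under the name $(T_{\aleph_0})$. By the theorem, a group with that property is Kazhdan in each of its Polish group topologies.

Behind the theorem lies a statement about arbitrary representations (Theorem~\ref{thm:closed}): \emph{a class of representations of a Polish group that is closed under direct sums, subrepresentations and sequential limits is closed under weak containment}. This is a non-commutative relative of the Banach--Dieudonn\'e theorem. Its closest predecessors are the theorem of Chasco \cite{Cha} and Au{\ss}enhofer \cite{Auh} that the dual of a metrizable abelian group is a $k$-space, and the work \cite{FHU} on precompact metrizable groups.

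Condition (c) is easy to check. Following Rosendal \cite{Ros13}, a group $G$ has \emph{property $(\mathrm{OB}_m)$} if for every identity neighborhood $U$ there is a finite set $F$ with $G=(UF)^m$. It has \emph{property (OB)} if the same holds with $m$ allowed to depend on $U$.

\begin{cor*}
Every Polish group with property $(\mathrm{OB}_m)$, for some $m$, has Property~(T). This applies to the automorphism group of every countable saturated structure, and of every separable, approximately $\aleph_0$-saturated metric structure.
\end{cor*}

Roelcke precompact groups have $(\mathrm{OB}_2)$, so their Property~(T) is a special case, now obtained without any model theory. Our method gives compact Kazhdan sets, and does not recover the two-element Kazhdan sets of \cite{Iba21}.

We also show that Property~(T) passes to Polish inverse limits, and we answer the question from \cite{Iba21}: a Polish group $G$ is Kazhdan if and only if $L^0([0,1],G)\rtimes\Aut(\lambda)$ is, and then the latter has a Kazhdan set with three elements. These applications are in Section~\ref{sec:special}.

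Finally, let $S$ be a countable set, let $G\leq\Sym(S)$ be closed, and write $\cM(S^n)$ for the simplex of $G$-invariant probability measures on $2^{S^n}$. In Section~\ref{sec:perm} we prove:

\begin{theorem*}
The group $G$ has Property~(T) if and only if $\cM(S^n)$ is a Bauer simplex for every $n$. There is a transitive closed permutation group that has property (OB), hence (FH), but not Property~(T), and for which $\cM(S)$ is neither Bauer nor Poulsen.
\end{theorem*}

This answers Austin's question, even for transitive actions, and the question from \cite{Iba26}. It also shows that the uniform bound $m$ in the corollary, and the passage from Hilbert spaces to Hilbert modules in (d), are needed already for non-Archimedean groups.

\subsection*{Main ideas}
Suppose that (b) holds. We look for a compactly supported probability measure $\mu$ with $\norm{\pi(\mu)}\leq\epsilon$ for every representation $\pi$ without invariant vectors. Equivalently, we want $\int f\,d\mu\geq-\epsilon$ for every $f$ in the convex set $\cK$ of coefficients $g\mapsto\re\ip{\pi(g)\xi,\eta}$ of such representations, with $\norm\xi,\norm\eta\leq1$.

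Each $f\in\cK$ satisfies $\sup_Gf\geq0$. We regard this as the first of a series of inequalities of the form
$$\textstyle\sum_i w_i\sup_{O_i}f\geq-\epsilon\qquad(f\in\cK),$$
where the $O_i$ are finitely many open sets and $(w_i)$ is a probability vector. At each step we replace every $O_i$ by finitely many smaller open sets, among which its weight is shared. The sets form a finitely branching tree, and by completeness the branches converge to a compact set carrying the desired measure.

If some step were impossible, separation in finite dimensions would produce a \emph{sequence} of coefficients that are too small on more and more open sets. The ultraproduct of the corresponding representations is not continuous, and may well have invariant vectors. However, it has a continuous part, and by (b) this part has no invariant vectors. The key lemma says:

\smallskip
\begin{itemize}[leftmargin=15pt]
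\item[]\emph{Every vector of the ultraproduct can be moved into the continuous part by averaging over arbitrarily small neighborhoods of the identity.}
\end{itemize}
\smallskip
Such averaging cannot increase the supremum of a coefficient, except by slightly enlarging the open set on which it is taken. We thus obtain an element of $\cK$ that violates the inequality of the previous step. No multiplicative constant is lost in this argument, which is what allows us to repeat it infinitely often.

The key lemma is proved in Section~\ref{sec:prelim}. The tree is built in Section~\ref{sec:minimax}, which involves no groups, and the two are combined in Section~\ref{sec:closed}.

\noindent\hrulefill

\section{Preliminaries on positive definite functions and ultraproducts}\label{sec:prelim}

Throughout the paper, $G$ is a Polish group with identity $e$, and $\cU$ is a fixed free ultrafilter on $\N$.

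\subsection{Representations and Kazhdan pairs}
A \emph{representation} is a continuous unitary representation $\pi$ on a complex Hilbert space, not necessarily separable. We often write $g\xi$ for $\pi(g)\xi$. We denote by $P_\pi$ the orthogonal projection onto the invariant vectors. The vector $P_\pi\xi$ is the element of least norm in the closed convex hull of $G\xi$. In particular,
\begin{equation}\label{eq:hull}
\norm{\xi-P_\pi\xi}\leq\sup_{g\in G}\norm{g\xi-\xi}.
\end{equation}
We say that $\pi$ has \emph{no invariant vectors} if $P_\pi=0$. For a compactly supported probability measure $\mu$ on $G$ we put $\pi(\mu)\xi=\int g\xi\,d\mu(g)$.

Given any subset $Q\subseteq G$ and $\epsilon>0$, we call $(Q,\epsilon)$ a \emph{Kazhdan pair} if $\sup_{g\in Q}\norm{g\xi-\xi}\geq\epsilon\norm\xi$ for every vector $\xi$ of every representation with no invariant vectors. Then $Q$ is a \emph{Kazhdan set}. \emph{Property~(T)} means that there is a compact Kazhdan set. A sequence of vectors $(\xi_k)$ is \emph{asymptotically invariant} if $\norm{g\xi_k-\xi_k}\to0$ for each $g\in G$.

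We write $\cP(G)$ for the set of continuous positive definite functions with $\varphi(e)=1$, and $\cP(\pi)$ for the set of those of the form $\ip{\pi(\cdot)\xi,\xi}$.

\subsection{Pointwise convergence}
We will use the following standard consequence of Baire's theorem.

\begin{lem}\label{lem:baire}
Let $\xi_k$ be vectors of representations $\pi_k$, and let $\ell_k(g)=\norm{g\xi_k-\xi_k}$. If $\ell_k$ converges pointwise to a continuous function $\ell$, then $\sup_k\ell_k(u)\to0$ as $u\to e$.
\end{lem}
\begin{proof}
Let $\epsilon>0$. The closed sets $\set{g:\ell_k(g)\leq\epsilon\text{ for all }k\geq n}$ cover the non-empty open set $\set{\ell<\epsilon}$, so one of them contains a non-empty open set $O$. The $\ell_k$ are symmetric and subadditive, so $\ell_k\leq2\epsilon$ on the identity neighborhood $O\inv O$ for $k\geq n$. The finitely many remaining $\ell_k$ are continuous.
\end{proof}

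If $\varphi_k=\ip{\pi_k(\cdot)\xi_k,\xi_k}\in\cP(G)$, then $\ell_k^2=2-2\re\varphi_k$ and $|\varphi_k(gu)-\varphi_k(g)|\leq\ell_k(u)$. Hence a sequence in $\cP(G)$ that converges pointwise to an element of $\cP(G)$ is equicontinuous, and converges uniformly on compact sets.

\subsection{Continuous ultraproducts}
Let $(\pi_k,H_k)$ be a sequence of representations, and let $H$ be the ultraproduct of the $H_k$ along $\cU$. The group $G$ acts on $H$ by unitaries, in general discontinuously. For $\xi\in H$ represented by $(\xi_k)$ and an identity neighborhood $U$, set
$$\osc_U(\xi)=\lim_\cU\sup_{u\in U}\norm{u\xi_k-\xi_k}.$$
This is a well-defined seminorm, bounded by $2\norm\xi$, and $\osc_{gUg\inv}(g\xi)=\osc_U(\xi)$. Therefore
$$H_c=\set{\xi\in H:\textstyle\inf_U\osc_U(\xi)=0}$$
is a closed invariant subspace, on which $G$ acts continuously. We call the resulting representation $\pi_c$ the \emph{continuous ultraproduct} of the $\pi_k$. Constructions of this kind are familiar for locally compact groups; see for instance \cite{CCS}.

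\begin{lem}\label{lem:extract}
Every $\varphi\in\cP(\pi_c)$ is the pointwise limit of a sequence in $\bigcup_k\cP(\pi_k)$.
\end{lem}
\begin{proof}
Let $\varphi$ be given by a unit vector $\zeta\in H_c$, represented by $(\zeta_k)$. We may assume that the $\zeta_k$ are unit vectors, and we let $\varphi_k\in\cP(\pi_k)$ be the associated functions. Fix a dense sequence $(g_i)$ in $G$, and open identity neighborhoods $U_m$ with $\osc_{U_m}(\zeta)<1/m$. For each $n$, choose an index $k=k_n$ such that
$$\sup_{u\in U_m}\norm{u\zeta_k-\zeta_k}<1/m\quad\text{and}\quad|\varphi_k(g_i)-\varphi(g_i)|<1/n\qquad\text{for all }m,i\leq n.$$
Given $g$ and $m$, pick $g_i\in gU_m$. For $n\geq m,i$ we get $|\varphi_{k_n}(g)-\varphi(g)|\leq2/m+1/n$. Hence $\varphi_{k_n}(g)\to\varphi(g)$.
\end{proof}

The next lemma is the key one.

\begin{lem}\label{lem:key}
For every $\xi=(\xi_k)\in H$ there is $\zeta\in H_c$, with $\norm\zeta\leq\norm\xi$, such that
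$$\re\ip{g\zeta,\eta}\leq\lim_\cU\sup_{h\in O}\re\ip{h\xi_k,\eta_k}$$
for every $\eta=(\eta_k)\in H$, every open set $O\subseteq G$ and every $g\in O$.
\end{lem}
\begin{proof}
For an identity neighborhood $U$, consider the elements of $H$ that have a representative whose $k$-th entry lies in the convex hull of $U\xi_k$ for every $k$. Let $C_U$ be the closure of this set. It is convex, contains $\xi$, and decreases as $U$ decreases. Let $\zeta_U$ be its element of least norm, and put
$$r=\sup_U\norm{\zeta_U}\leq\norm\xi,\qquad\delta_U=\big(r^2-\norm{\zeta_U}^2\big)^{1/2}.$$
Then $\delta_U\to0$ as $U$ decreases. Every $x\in C_U$ satisfies $\norm{x-\zeta_U}^2\leq\norm x^2-\norm{\zeta_U}^2$. Thus:
\begin{equation}\label{eq:near}
x\in C_U\text{ and }\norm x\leq r\quad\Longrightarrow\quad\norm{x-\zeta_U}\leq\delta_U.
\end{equation}
In particular, $\norm{\zeta_V-\zeta_U}\leq\delta_U$ for $V\subseteq U$. So the net $(\zeta_U)$ converges to a vector $\zeta$ of norm $r$, which belongs to every $C_U$.

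We check that $\zeta\in H_c$. Given $U$, take $V$ with $V^2\subseteq U$. Any sequence $(u_k)$ in $V$ defines a unitary $\tilde u=(\pi_k(u_k))$ of $H$, which maps $C_V$ into $C_U$. Then \eqref{eq:near} applies to both $\zeta$ and $\tilde u\zeta$, so $\norm{\tilde u\zeta-\zeta}\leq2\delta_U$. As the sequence $(u_k)$ is arbitrary, $\osc_V(\zeta)\leq2\delta_U$.

Finally, given $g\in O$, take $U$ with $gU\subseteq O$. By convexity and continuity, the inequality of the statement holds with any element of $C_U$ in place of $\zeta$. In particular it holds for $\zeta$.
\end{proof}

\noindent\hrulefill

\section{A minimax theorem for Polish spaces}\label{sec:minimax}

In this section, $X$ is a non-empty Polish space with a fixed complete metric.

\begin{defin}
A non-empty, convex, uniformly bounded set $\cK$ of continuous real functions on $X$ is \emph{admissible} if for every sequence $(f_k)$ in $\cK$ there is $f\in\cK$ such that
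\begin{equation}\label{eq:adm}
f(x)\leq\lim_\cU\sup_Of_k\qquad\text{whenever $O$ is open and $x\in O$.}
\end{equation}
\end{defin}

If $\cK$ is admissible and $h$ is bounded and continuous, then $\cK-h$ is admissible. To see this, apply \eqref{eq:adm} to smaller neighborhoods of $x$ on which $h$ is almost constant.

We will use the finite minimax lemma in the following form.

\begin{lem}\label{lem:finite}
Let $(s_\sigma)$ be a finite family of convex real functions on a non-empty convex set $\cK$, with $\max_\sigma s_\sigma\geq c$ on $\cK$. Then $\sum\alpha_\sigma s_\sigma\geq c$ on $\cK$ for some probability vector $(\alpha_\sigma)$.
\end{lem}
\begin{proof}
The set of vectors $(t_\sigma)$ that dominate $(s_\sigma(f))$ for some $f\in\cK$ is convex. It is disjoint from the open convex set $\set{t:t_\sigma<c\text{ for all }\sigma}$. A separating functional has non-negative coefficients, which we normalize.
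\end{proof}

A \emph{pattern} is a finite family $\bp=(w_i,O_i)_{i\in I}$, where $(w_i)$ is a probability vector and the $O_i\subseteq X$ are non-empty open sets. We write
$$\bp(f)=\sum_{i\in I}w_i\sup_{O_i}f.$$
A \emph{$\delta$-refinement} of $\bp$ is a pattern $(w_{ij},O_{ij})$ such that $\sum_jw_{ij}=w_i$, and each $O_{ij}$ has diameter at most $\delta$ and closure contained in $O_i$.

\begin{lem}\label{lem:refine}
Let $\cK$ be admissible, and suppose $\bp\geq c$ on $\cK$. Then, for all $\delta,\epsilon>0$, there is a $\delta$-refinement $\bp'$ of $\bp$ with $\bp'\geq c-\epsilon$ on $\cK$.
\end{lem}
\begin{proof}
Cover each $O_i$ by non-empty open sets $O_{ij}$, $j\in\N$, of diameter at most $\delta$ and with closure contained in $O_i$. For $\sigma\colon I\to\N$, consider the convex function
$$s_\sigma(f)=\sum_{i\in I}w_i\sup_{O_{i\sigma(i)}}f.$$
Let $J_k=\set{0,\dots,k}^I$. We claim that there is $k$ such that $\max_{\sigma\in J_k}s_\sigma\geq c-\epsilon$ on $\cK$.

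Otherwise, for each $k$ choose $f_k\in\cK$ with $s_\sigma(f_k)<c-\epsilon$ for all $\sigma\in J_k$. Let $f\in\cK$ satisfy \eqref{eq:adm}. Given any points $x_i\in O_i$, choose $\sigma$ with $x_i\in O_{i\sigma(i)}$ for all $i$. Then $\sigma\in J_k$ for all large $k$, so
$$\sum_{i\in I}w_if(x_i)\leq\lim_\cU s_\sigma(f_k)\leq c-\epsilon.$$
Taking the supremum over the $x_i$ gives $\bp(f)\leq c-\epsilon$, a contradiction.

Fix $k$ as in the claim. By Lemma~\ref{lem:finite}, there is a probability vector $(\alpha_\sigma)_{\sigma\in J_k}$ with $\sum\alpha_\sigma s_\sigma\geq c-\epsilon$ on $\cK$. For $j\leq k$, set $w_{ij}=w_i\sum_{\sigma(i)=j}\alpha_\sigma$. The resulting pattern satisfies $\bp'=\sum\alpha_\sigma s_\sigma$.
\end{proof}

\begin{theorem}\label{thm:minimax}
If $\cK$ is admissible, then
$$\min_{f\in\cK}\ \sup_Xf=\sup_\mu\ \inf_{f\in\cK}\int f\,d\mu,$$
where $\mu$ ranges over the compactly supported Borel probability measures on $X$.
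\end{theorem}
\begin{proof}
Let $c=\inf_{f\in\cK}\sup_Xf$. This infimum is attained, by \eqref{eq:adm} applied to a minimizing sequence and $O=X$. It is clearly at least the right-hand side.

Let $\epsilon>0$, and let $\bp_0$ be the pattern consisting of the single pair $(1,X)$. By Lemma~\ref{lem:refine}, there are patterns $\bp_n$ such that $\bp_{n+1}$ is a $2^{-n}$-refinement of $\bp_n$ and $\bp_n\geq c-\epsilon(1-2^{-n})$ on $\cK$.

The index sets of the $\bp_n$ are the levels of a finitely branching tree. Its space of branches $B$ is compact, and the weights define a probability measure $\beta$ on $B$. For $b\in B$, let $O_n(b)$ be the open set at level $n$ along $b$. By completeness, $\bigcap_nO_n(b)$ consists of a single point $x(b)$, and the map $x\colon B\to X$ is continuous. So $\mu=x_*\beta$ has compact support. For $f\in\cK$, continuity of $f$ and bounded convergence give
$$\int f\,d\mu=\lim_n\int_B\sup_{O_n(b)}f\ d\beta(b)=\lim_n\bp_n(f)\geq c-\epsilon.\qedhere$$
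\end{proof}

\noindent\hrulefill

\section{Closed classes of representations}\label{sec:closed}

A class $\Sigma$ of representations of $G$ is \emph{hereditary} if it contains the zero representation and is closed under equivalence, subrepresentations and arbitrary direct sums. We put $\cP(\Sigma)=\bigcup_{\pi\in\Sigma}\cP(\pi)$. Every representation is a sum of cyclic ones, and a cyclic representation is determined by its positive definite function. Hence $\pi\in\Sigma$ if and only if $\cP(\pi)\subseteq\cP(\Sigma)$.

\begin{prop}\label{prop:adm}
Let $\Sigma$ be a hereditary class that is closed under continuous ultraproducts, and let $Z$ be a non-empty finite set of complex numbers of modulus one. Let $\cK(\Sigma,Z)$ be the set of functions on $G\times Z$ of the form
$$(g,z)\mapsto\re\big(z\ip{\pi(g)\xi,\eta}\big),\qquad\pi\in\Sigma,\quad\norm\xi,\norm\eta\leq1.$$
Then $\cK(\Sigma,Z)$ is admissible.
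\end{prop}
\begin{proof}
For convexity, use direct sums and the vectors $\sqrt t\,\xi\oplus\sqrt{1-t}\,\xi'$ and $\sqrt t\,\eta\oplus\sqrt{1-t}\,\eta'$. Now let $f_k$ be given by $(\pi_k,\xi_k,\eta_k)$. Let $\xi=(\xi_k)$ and $\eta=(\eta_k)$ in the ultraproduct, let $\zeta$ be given by Lemma~\ref{lem:key}, and let $\eta_c$ be the orthogonal projection of $\eta$ to $H_c$. As $\pi_c\in\Sigma$, the function
$$f(g,z)=\re\big(z\ip{g\zeta,\eta}\big)=\re\big(z\ip{\pi_c(g)\zeta,\eta_c}\big)$$
belongs to $\cK(\Sigma,Z)$. It satisfies \eqref{eq:adm} by Lemma~\ref{lem:key}, applied to the vectors $\bar z\eta$.
\end{proof}

\begin{theorem}\label{thm:closed}
For a hereditary class $\Sigma$ of representations of a Polish group $G$, the following are equivalent.
\begin{enumerate}
\item $\cP(\Sigma)$ is closed in $\cP(G)$ for uniform convergence on compact sets.
\item If a sequence in $\cP(\Sigma)$ converges pointwise to $\varphi\in\cP(G)$, then $\varphi\in\cP(\Sigma)$.
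\item $\Sigma$ is closed under continuous ultraproducts.
\end{enumerate}
In that case, every representation weakly contained in a member of $\Sigma$ belongs to $\Sigma$.
\end{theorem}
\begin{proof}
The implication (1)$\Rightarrow$(2) follows from Lemma~\ref{lem:baire}, and (2)$\Rightarrow$(3) from Lemma~\ref{lem:extract}. The last assertion follows from (1) and the definition of weak containment.

Assume (3), and let $\varphi\in\cP(G)\setminus\cP(\Sigma)$. Put $Z=\set{\pm1,\pm i}$, $\cK=\cK(\Sigma,Z)$ and $h(g,z)=\re(z\varphi(g))$. We claim that no $f\in\cK$ satisfies $f\leq h$. Both functions are odd in $z$, so $f\leq h$ forces $f=h$. Then $\varphi=\ip{\pi(\cdot)\xi,\eta}$ with $\pi\in\Sigma$ and $\norm\xi,\norm\eta\leq1$. Since $\varphi(e)=1$, we get $\xi=\eta$, and so $\varphi\in\cP(\Sigma)$. This proves the claim.

Hence $\min_{f\in\cK}\sup(f-h)>0$. By Theorem~\ref{thm:minimax} applied to $\cK-h$, there are $\delta>0$ and a compactly supported probability measure $\mu$ on $G\times Z$ with $\int(f-h)\,d\mu\geq\delta$ for all $f\in\cK$. Let $Q$ be the projection to $G$ of the support of $\mu$. Then $\sup_Q|\psi-\varphi|\geq\delta$ for every $\psi\in\cP(\Sigma)$, so $\varphi$ is not in the closure of $\cP(\Sigma)$.
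\end{proof}

\noindent\hrulefill

\section{Property (T) for Polish groups}\label{sec:T}

\subsection{The sequential criterion}

\begin{theorem}\label{thm:main}
For a Polish group $G$, the following are equivalent.
\begin{enumerate}
\item\label{i:T} $G$ has Property~(T).
\item\label{i:local} There is $\epsilon>0$ such that, for every identity neighborhood $U$, there is a finite set $F$ for which $(U\cup F,\epsilon)$ is a Kazhdan pair.
\item\label{i:seq} Every representation with an asymptotically invariant sequence of unit vectors has a non-zero invariant vector.
\item\label{i:unif} Every sequence in $\cP(G)$ that converges pointwise to $1$ converges uniformly.
\item\label{i:measure} For every $\epsilon>0$ there is a compactly supported probability measure $\mu$ on $G$ such that $\norm{\pi(\mu)-P_\pi}\leq\epsilon$ for every representation $\pi$.
\end{enumerate}
\end{theorem}
\begin{proof}
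\eqref{i:T}$\Rightarrow$\eqref{i:local}. Let $(Q,2\epsilon)$ be a Kazhdan pair with $Q$ compact, and take a finite set $F$ with $Q\subseteq FU$.

\eqref{i:local}$\Rightarrow$\eqref{i:seq}. Let $(\xi_k)$ be an asymptotically invariant sequence of unit vectors. By Lemma~\ref{lem:baire}, there is $U$ whose elements move every $\xi_k$ by at most $\epsilon/2$. For large $k$, the same holds for the elements of the corresponding finite set $F$. So the representation has a non-zero invariant vector.

\eqref{i:seq}$\Leftrightarrow$\eqref{i:unif}. The backward implication follows from \eqref{eq:hull}. For the forward one, let $\varphi_k\to1$ pointwise, and realize the $\varphi_k$ by vectors $\xi_k$ of a single representation $\pi$. The vectors $\xi_k'=\xi_k-P_\pi\xi_k$ are asymptotically invariant and lie in a subrepresentation with no invariant vectors. By \eqref{i:seq}, $\norm{\xi_k'}\to0$. Finally, $|1-\varphi_k|\leq2\norm{\xi_k'}^2$ on $G$.

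\eqref{i:seq}$\Rightarrow$\eqref{i:measure}. Let $\Sigma$ be the hereditary class of representations with no invariant vectors. Suppose that a continuous ultraproduct of members of $\Sigma$ has an invariant unit vector. By Lemma~\ref{lem:extract}, some sequence in $\cP(\Sigma)$ converges pointwise to $1$. The direct sum of the corresponding representations then contradicts \eqref{i:seq}. So $\Sigma$ is closed under continuous ultraproducts, and $\cK=\cK(\Sigma,\set1)$ is an admissible set of functions on $G$.

For $\pi\in\Sigma$, the closed convex hull of each orbit contains $0$. Hence $\sup_Gf\geq0$ for every $f\in\cK$. By Theorem~\ref{thm:minimax}, there is a compactly supported $\mu$ such that $\re\ip{\pi(\mu)\xi,\eta}\geq-\epsilon$ for all $\pi\in\Sigma$ and $\norm\xi,\norm\eta\leq1$. That is, $\norm{\pi(\mu)}\leq\epsilon$ for all $\pi\in\Sigma$. For general $\pi$, apply this to the orthogonal complement of the invariant vectors.

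\eqref{i:measure}$\Rightarrow$\eqref{i:T}. Take $\mu$ for $\epsilon=1/2$, and let $Q$ be its support. If $P_\pi=0$, then $\sup_{g\in Q}\norm{g\xi-\xi}\geq\norm{\pi(\mu)\xi-\xi}\geq\norm\xi/2$.
\end{proof}

\subsection{Fixed points}
Let $E$ be a Hilbert module over a $C^*$-algebra $A$. By an \emph{affine action} of $G$ on $E$ we mean a continuous action of the form $\alpha(g)x=\pi(g)x+b(g)$, where each $\pi(g)$ is a linear bijection preserving the $A$-valued inner product. For example, if $H$ is a Hilbert space, the space $c_0(H)$ of null sequences in $H$ is a Hilbert module over $c_0$.

\begin{theorem}\label{thm:DG}
A Polish group has Property~(T) if and only if each of its affine actions on a Hilbert $C^*$-module has a fixed point. It is enough to consider the module $c_0(\ell^2)$.
\end{theorem}
\begin{proof}
Suppose that $G$ has Property~(T) and let $\alpha$ be an affine action on $E$. Take $\mu$ as in Theorem~\ref{thm:main}\eqref{i:measure} for $\epsilon=1/2$. Define $Tx=\int\alpha(g)x\,d\mu(g)$, and fix $x\in E$.

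Each state $\omega$ of $A$ gives a semi-inner product $\omega(\ip{\cdot,\cdot})$ on $E$ and an associated Hilbert space $E_\omega$, and the norm of $E$ is $\sup_\omega\norm\cdot_\omega$. The induced action on $E_\omega$ has a fixed point, because (T) implies (FH) for all topological groups \cite[Theorem~2.12.4]{BHV}. Write the image of $x$ in $E_\omega$ as $p+y$, where $p$ is the nearest fixed point. Then $y$ is orthogonal to the invariant vectors of the linear part $\pi_\omega$, and the image of $T^nx$ is $p+\pi_\omega(\mu)^ny$. It follows that $\norm y_\omega\leq2\norm{Tx-x}$ and
$$\norm{T^nx-p}_\omega\leq2^{1-n}\norm{Tx-x}.$$
The bound does not depend on $\omega$, so $(T^nx)$ converges in $E$. The limit is fixed in every $E_\omega$, hence in $E$.

Suppose now that $G$ does not have Property~(T). By Theorem~\ref{thm:main}, some representation $\pi$ with no invariant vectors has an asymptotically invariant sequence of unit vectors $(\xi_k)$. Passing to the subrepresentation they generate, and then to a countable multiple, we may assume that $\pi$ acts on $\ell^2$. Then $b(g)=(g\xi_k-\xi_k)_k$ is a cocycle for the coordinatewise action on $c_0(\ell^2)$. It is continuous by Lemma~\ref{lem:baire}. If $(x_k)$ were a fixed point of the associated affine action, each $x_k+\xi_k$ would be invariant. Thus $x_k=-\xi_k$, which is not a null sequence.
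\end{proof}

\subsection{Strong ergodicity}
A \emph{probability measure-preserving action} of $G$ is a continuous homomorphism $G\to\Aut(X,m)$, where $(X,m)$ is a standard probability space. It is \emph{strongly ergodic} if $m(A_k)(1-m(A_k))\to0$ for every sequence of sets such that $m(gA_k\sdiff A_k)\to0$ for all $g\in G$.

The proof of Connes and Weiss uses Gaussian actions, which are ergodic only for weakly mixing representations. To treat the almost periodic part we use the following case of a theorem of Fig\`a-Talamanca and Rider \cite{FR}. We include the short proof.

\begin{lem}\label{lem:FR}
Let $K$ be a compact metrizable group, and let $f\in L^2(K)$ be a unit vector of mean zero. There is a unitary $T$ of $L^2(K)$, commuting with left translations, such that $Tf$ has mean zero and $\norm{Tf}_4^4\leq4$.
\end{lem}
\begin{proof}
Write $f(x)=\sum_\sigma\sqrt{d_\sigma}\tr(A_\sigma\sigma(x))$, where $\sigma$ runs over the irreducible representations and $d_\sigma=\dim\sigma$. Then $\sum\norm{A_\sigma}_{\mathrm{HS}}^2=1$. Let $T$ replace each Fourier coefficient $A_\sigma$ by $U_\sigma A_\sigma$, where the $U_\sigma$ are independent Haar-distributed unitary matrices. This operator is unitary, commutes with left translations, and preserves the functions of mean zero.

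Fix $x\in K$, and let $(b_{\sigma j})_j$ be the singular values of $A_\sigma$, which are also those of $A_\sigma\sigma(x)$. By invariance of Haar measure, $Tf(x)$ is distributed as $\sum_{\sigma,j}b_{\sigma j}\theta_{\sigma j}Y_{\sigma j}$. Here $Y_{\sigma j}=\sqrt{d_\sigma}\,|(U_\sigma)_{jj}|$, and the $\theta_{\sigma j}$ are uniform phases, independent of each other and of the $U_\sigma$. We have $\mathbb EY_{\sigma j}^4=2d_\sigma/(d_\sigma+1)\leq2$. Integrating first over the phases and then using Minkowski's inequality, we get
$$\mathbb E|Tf(x)|^4\leq2\,\mathbb E\Big(\sum b_{\sigma j}^2Y_{\sigma j}^2\Big)^2\leq4.$$
(If the sum is infinite, apply this to its partial sums and use Fatou's lemma.) Now integrate over $x$.
\end{proof}

\begin{theorem}\label{thm:CW}
A Polish group has Property~(T) if and only if each of its ergodic probability measure-preserving actions is strongly ergodic.
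\end{theorem}
\begin{proof}
For the forward implication, apply Theorem~\ref{thm:main}\eqref{i:seq} to the vectors $1_{A_k}-m(A_k)$ in the space of square-integrable functions of mean zero.

Suppose that $G$ does not have Property~(T). Let $\pi$ be a separable representation with no invariant vectors and with an asymptotically invariant sequence of unit vectors $(\xi_k)$. Split $\pi$ into a sum of finite-dimensional representations and a part with no non-zero finite-dimensional subrepresentations. After passing to a subsequence, projecting and normalizing, we may assume that $\pi$ is equal to one of the two parts.

If $\pi$ has no finite-dimensional subrepresentations, the Gaussian action associated with the underlying real representation is ergodic \cite[Appendix~E]{Kec}. Let $A_k$ be the set where the Gaussian variable attached to $\xi_k$ is positive. Then $m(A_k)=1/2$, and $m(gA_k\sdiff A_k)$ is proportional to $\arccos\re\ip{g\xi_k,\xi_k}$, which tends to $0$.

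Otherwise, the closure $K$ of $\pi(G)$ is a compact metrizable group. The action of $G$ on $K$ by left translations is ergodic for Haar measure $m$. By the Peter--Weyl theorem, the cyclic representation generated by $\xi_k$ embeds in the functions of mean zero in $L^2(K)$. We apply Lemma~\ref{lem:FR} to the image of $\xi_k$, and keep the real or the imaginary part of the result. This gives real functions $h_k$ of mean zero with
$$\norm{h_k}_2^2\geq1/2,\qquad\norm{h_k}_4^4\leq4,\qquad\norm{gh_k-h_k}_2\leq\norm{g\xi_k-\xi_k}.$$
Along a subsequence, the laws of the $h_k$ converge weakly to a probability measure $\nu$ on $\R$. By the bound on fourth moments, $\nu$ has mean zero and variance at least $1/2$. So there is $t$ with $\nu(\set t)=0$ and $0<\nu((t,\infty))<1$. Put $A_k=\set{h_k>t}$, so that $m(A_k)\to\nu((t,\infty))$. For every $\delta>0$,
$$m(gA_k\sdiff A_k)\leq m(|h_k-t|\leq\delta)+\delta^{-2}\norm{gh_k-h_k}_2^2.$$
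The upper limit of the right-hand side is at most $\nu([t-\delta,t+\delta])$. Letting $\delta\to0$, we get $m(gA_k\sdiff A_k)\to0$. In both cases, we have an ergodic action that is not strongly ergodic.
\end{proof}

Theorems~\ref{thm:main}, \ref{thm:DG} and~\ref{thm:CW} together give the first theorem of the introduction.

\noindent\hrulefill

\section{Permutation groups}\label{sec:perm}

Let $G$ be a closed subgroup of $\Sym(S)$, with $S$ countable. The extreme points of the simplex $\cM(S^n)$ are the ergodic measures. The simplex is \emph{Bauer} if they form a closed set, and \emph{Poulsen} if they form a dense set.

For any ergodic action and any set $C$, the constant $m(C)$ lies in the closed convex hull of the translates of $1_C$. Taking $L^1$ norms, we get
\begin{equation}\label{eq:erg}
\sup_{g\in G}m(gC\sdiff C)\geq2m(C)(1-m(C)).
\end{equation}

\subsection{The Bauer and Poulsen cases}

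\begin{theorem}\label{thm:GW}
$G$ has Property~(T) if and only if $\cM(S^n)$ is Bauer for every $n$.
\end{theorem}
\begin{proof}
The forward implication is known: the invariant measures of any continuous action of a Kazhdan group on a compact space form a Bauer simplex, if there are any \cite{GW,ET,Iba26}.

Suppose that $G$ is not Kazhdan. By Theorem~\ref{thm:CW}, there are an ergodic action and sets $A_k$ with $m(A_k)\to\alpha\in(0,1)$ and $m(gA_k\sdiff A_k)\to0$ for all $g$. Let $\epsilon>0$. By Lemma~\ref{lem:baire}, there is a tuple $s\in S^n$ whose stabilizer $V$ satisfies $m(vA_k\sdiff A_k)\leq\epsilon$ for all $v\in V$ and all $k$. The projection $f_k$ of $1_{A_k}$ onto the $V$-invariant functions then satisfies $\norm{f_k-1_{A_k}}_1\leq\epsilon$. So $B_k=\set{f_k>1/2}$ is $V$-invariant and $m(A_k\sdiff B_k)\leq2\epsilon$.

Define a process indexed by $S^n$ by placing $1_{gB_k}$ at the coordinate $gs$, and $0$ outside the orbit of $s$. Its law $m_k\in\cM(S^n)$ is ergodic, being a factor of an ergodic action. Let $m_\infty$ be a limit point of $(m_k)$, and let $C=\set{x:x(s)=1}$. Then $|m_\infty(C)-\alpha|\leq2\epsilon$, and $m_\infty(gC\sdiff C)\leq4\epsilon$ for all $g$. If $\epsilon$ is small enough, \eqref{eq:erg} shows that $m_\infty$ is not ergodic.
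\end{proof}

The Poulsen case is governed by a different condition. A kernel on $S$ is \emph{of negative type} if it has the form $\psi(s,t)=\norm{b(s)-b(t)}^2$ for a map $b$ into a Hilbert space. The following proposition combines the arguments of Guichardet and of Glasner and Weiss.

\begin{prop}\label{prop:poulsen}
Suppose that $G$ is transitive on $S$. Then $\cM(S)$ is Poulsen if and only if there is an unbounded $G$-invariant kernel of negative type on $S$.
\end{prop}
\begin{proof}
Let $m_*$ be the average of the Dirac measures at the two constant configurations. Suppose that $m_k\to m_*$, with $m_k$ ergodic. The kernels $\psi_k(s,t)=m_k(x(s)\neq x(t))$ are invariant, of negative type, and tend to $0$ pointwise. By \eqref{eq:erg}, $\sup\psi_k\geq1/3$ for large $k$. Along a fast enough subsequence, $\sum_j2^j\psi_{k_j}$ is finite everywhere and unbounded.

Conversely, let $\psi$ be such a kernel. For $\tau>0$, Schoenberg's theorem gives a centered Gaussian process $(Z_s)$ with covariance $e^{-\tau\psi}$. Let $\nu_\tau\in\cM(S)$ be the law of $(1_{Z_s>0})$, so that $\nu_\tau\to m_*$ as $\tau\to0$. By transitivity and the triangle inequality for $\sqrt\psi$, there are $g_j\in G$ with $\psi(g_js,t)\to\infty$ for all $s,t$. Thus $\nu_\tau$ is mixing along $(g_j)$, hence weakly mixing.

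Given ergodic $m_0,m_1\in\cM(S)$, let $\rho$ be an ergodic joining of them. Then $\rho\otimes\nu_\tau$ is ergodic. So is its image under the map $(x_0,x_1,y)\mapsto(x_{y(s)}(s))_{s\in S}$, and this image tends to $(m_0+m_1)/2$ as $\tau\to0$. Therefore the closure of the ergodic measures is convex. By the Krein--Milman theorem, it is all of $\cM(S)$.
\end{proof}

\subsection{A group with (FH) and without (T)}
A \emph{configuration} is a finite set $A$ with a sequence of symmetric, strictly positive definite matrices $c_k\colon A\times A\to\mathbb Q$, $k\in\N$, having ones on the diagonal. We require that for all large $k$ the matrix $c_k$ be \emph{standard}, meaning that all its off-diagonal entries are $1/2$. We view configurations as relational structures, with relations ``$c_k(s,t)=r$''. They form a hereditary class with countably many isomorphism types.

Let $B_1$ and $B_2$ be configurations that agree on $A=B_1\cap B_2$, which may be empty. Let $l$ be such that both are standard for all $k\geq l$. Their \emph{$l$-amalgam} is the following configuration on $B_1\cup B_2$. For $k\geq l$, we let $c_k$ be standard. For $k<l$, we realize $B_1$ and $B_2$ as families of vectors with the given Gram matrices, whose components orthogonal to the span of $A$ are orthogonal to each other. The union is linearly independent, and the new inner products are the rational numbers $c_k(s,A)\,c_k(A,A)\inv c_k(A,t)$. They are zero if $A$ is empty.

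Thus configurations form a Fra\"iss\'e class. Let $S$ be its limit and $G=\Aut(S)$. This is a transitive closed subgroup of $\Sym(S)$.

\begin{theorem}\label{thm:example}
The group $G$ has property (OB), hence (FH), but not Property~(T). The simplex $\cM(S)$ is neither Bauer nor Poulsen.
\end{theorem}
\begin{proof}
Let $m_k\in\cM(S)$ be the law of $(1_{Z_s>0})$, where $(Z_s)$ is the centered Gaussian process with covariance $c_k$. Given a finite set $A\subseteq S$, consider the $l$-amalgam of two disjoint copies of $A$, for a large $l>k$. By homogeneity, there is $g\in G$ such that $c_k$ vanishes on $A\times gA$. So every clopen set is $m_k$-independent from one of its translates, and therefore $m_k$ is ergodic.

The $m_k$ converge to the measure $m$ defined in the same way from the standard covariance. For $C=\set{x:x(s)=1}$ we have $m(C)=1/2$, and $m(gC\sdiff C)\leq\arccos(1/2)/\pi=1/3$ for all $g$. By \eqref{eq:erg}, $m$ is not ergodic. Hence $\cM(S)$ is not Bauer, and $G$ does not have Property~(T).

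We now prove (OB). Let $a$ be a tuple of $n\geq1$ distinct points, and let $V$ be its stabilizer. Fix $l_0$ such that $a$ is standard for $k\geq l_0$. For $l\geq l_0$, let $R_l$ be the set of pairs $(x,y)$ of disjoint translates of $a$ such that all entries of $c_k$ between $x$ and $y$ are $0$ for $k<l$, and $1/2$ for $k\geq l$. The relation $R_l$ is symmetric and is a single $G$-orbit.

We claim that every pair in $R_l$ is joined by an $R_{l_0}$-path of length $n+1$. By homogeneity, it suffices to define one configuration on disjoint copies $z_0,\dots,z_{n+1}$ of $a$ with $(z_j,z_{j+1})\in R_{l_0}$ and $(z_0,z_{n+1})\in R_l$. For $k<l_0$, we make the copies pairwise orthogonal. For $k\geq l$, we let $c_k$ be standard. For $l_0\leq k<l$, we put
$$c_k=D\otimes J+\tfrac12\,I\otimes\big(I-\tfrac1nJ\big),\qquad D_{jj'}=\frac{n+1-|j-j'|}{2n}\quad(0\leq j,j'\leq n+1),$$
where $J$ is the $n\times n$ matrix of ones. The matrix $D$ is the Gram matrix of the linearly independent vectors $(2n)^{-1/2}(e_j+\dots+e_{j+n})$, for an orthonormal sequence $(e_i)$. Since $J/n$ is a projection, $c_k$ is strictly positive definite. Its diagonal blocks equal $(I+J)/2$, so they are standard. The blocks between consecutive copies equal $J/2$, and the block between $z_0$ and $z_{n+1}$ is zero. This proves the claim.

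Given $g\in G$, choose $l\geq l_0$ such that $a\cup ga$ is standard for $k\geq l$. The $l$-amalgam of $a\cup ga$ with a disjoint copy of $a$ provides a tuple $w$ with $(a,w),(ga,w)\in R_l$. So $a$ and $ga$ are joined by an $R_{l_0}$-path of length $2n+2$. If we fix $f\in G$ with $(a,fa)\in R_{l_0}$, this says that
$$G=(Vf)^{2n+2}\,V.$$
Thus $G$ has (OB). Every continuous isometric action of $G$ then has bounded orbits, which gives (FH). For the same reason, every invariant kernel of negative type on $S$ is bounded. By Proposition~\ref{prop:poulsen}, $\cM(S)$ is not Poulsen.
\end{proof}

\noindent\hrulefill

\section{Special cases}\label{sec:special}

\begin{theorem}\label{thm:OBm}
Every Polish group with property $(\mathrm{OB}_m)$ has Property~(T).
\end{theorem}
\begin{proof}
Given $U$, take a finite set $F$ with $G=(UF)^m$. If $U\cup F$ moves a vector by at most $\delta$, then $G$ moves it by at most $2m\delta$. By \eqref{eq:hull}, $(U\cup F,1/2m)$ is a Kazhdan pair. Now apply Theorem~\ref{thm:main}.
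\end{proof}

\subsection*{The case of saturated structures}
Let $M$ be a separable metric structure in a countable language; see \cite{BBHU} for the basic notions. It is \emph{approximately $\aleph_0$-saturated} if, for all finite tuples $a$ in $M$ and $c$ in an elementary extension and every $\delta>0$, there are $a',c'$ in $M$ with $a'c'\equiv ac$ and $d(a,a')<\delta$. Examples are the $\aleph_0$-categorical structures and the countable saturated classical structures. The latter include the algebraically closed fields of countably infinite transcendence degree.

Such a structure realizes all types over $\emptyset$, and tuples of the same type have the same closed orbit \cite[\S1]{BU}. Consequently, with the maximum metric on tuples, the usual metric $\partial$ on types over $\emptyset$ is separable and is given by
\begin{equation}\label{eq:types}
\partial(\tp(u),\tp(v))=\inf_{g\in\Aut(M)}d(gu,v)\qquad(u,v\text{ in }M).
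\end{equation}
Its closed balls are closed in the logic topology.

Rosendal \cite{Ros14} proved (OB) for countable saturated models of $\omega$-stable theories. The proof below needs no stability. It adapts a covering argument of Newelski and Petrykowski \cite{NP}.

\begin{theorem}
If $M$ is separable and approximately $\aleph_0$-saturated, then $G=\Aut(M)$ has property $(\mathrm{OB}_4)$, and hence Property~(T).
\end{theorem}
\begin{proof}
Consider a basic neighborhood $U=\set{g:d(ga,a)<6\delta}$, and let $p=\tp(a)$. Let $Y$ be a minimal non-empty closed $G$-invariant subset of the compact space of types over $M$ that extend $p$. For a type $q$ of a pair of realizations of $p$, and a realization $b$ of $p$ in $M$, consider the closed set
$$Y(q,b)=\set{\tp(c/M)\in Y:\partial(\tp(c,b),q)\leq\delta}.$$
Countably many sets of the form $Y(q,a)$ cover $Y$, so one of them has non-empty interior in $Y$. Fix this $q$. By minimality and compactness, there is a finite set $F_0\subseteq G$ such that the sets $gY(q,a)=Y(q,ga)$, $g\in F_0$, cover $Y$. Realize $q$ by $(c_0,a_0)$ in $M$, and choose $f_0,f_1\in G$ with $d(f_0a,a_0)<\delta$ and $d(f_1a,c_0)<\delta$.

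Let $h\in G$, and pick $r\in Y$. Applying the covering to $r$ and to $h\inv r$, we find $g_1,g_2\in F_0$ such that $r\in Y(q,a_1)\cap Y(q,a_2)$, where $a_1=g_1a$ and $a_2=hg_2a$. By approximate saturation, there is $c$ in $M$ with $\partial(\tp(c,a_j),q)<2\delta$ for $j=1,2$. By \eqref{eq:types}, there are $k_j\in G$ sending $(c_0,a_0)$ to within less than $2\delta$ of $(c,a_j)$. Then $d(k_jf_0a,a_j)<3\delta$ and $d(k_1f_1a,k_2f_1a)<6\delta$. So the elements
$$u_1=g_1\inv k_1f_0,\qquad u_2=f_1\inv k_1\inv k_2f_1,\qquad u_3=f_0\inv k_2\inv hg_2$$
belong to $U$. Since $h=g_1u_1(f_0\inv f_1)u_2(f_1\inv f_0)u_3g_2\inv$, we get $G=(UF)^4$ for the finite set $F=F_0\cup F_0\inv\cup\set{f_0\inv f_1,f_1\inv f_0}$.
\end{proof}

\subsection*{The case of inverse limits}
Pestov \cite{Pes} showed that products of Kazhdan groups are Kazhdan. For Polish groups we can go further.

\begin{cor}
Let $G$ be a Polish group in which every identity neighborhood contains a closed normal subgroup $N$ such that $G/N$ has Property~(T). Then $G$ has Property~(T).
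\end{cor}
\begin{proof}
Let $(\xi_k)$ be an asymptotically invariant sequence of unit vectors. By Lemma~\ref{lem:baire}, some $N$ as in the statement moves every $\xi_k$ by at most $1/2$. The projections of the $\xi_k$ to the $N$-invariant vectors have norm at least $1/2$, by \eqref{eq:hull}. They are asymptotically invariant in a representation of $G/N$, which therefore has a non-zero invariant vector.
\end{proof}

\subsection*{The case of randomized groups}
Let $\lambda$ be Lebesgue measure on $[0,1]$. For a Polish group $G$, let $L=L^0([0,1],G)$, with the topology of convergence in measure, and let $W=L\rtimes\Aut(\lambda)$. We will use that $\Aut(\lambda)$ has a Kazhdan pair $(Q_0,\kappa)$ with $|Q_0|=2$ \cite[\S5]{Iba21}.

\begin{theorem}
The group $W$ has Property~(T) if and only if $G$ does. In that case, $W$ has a Kazhdan set with three elements.
\end{theorem}
\begin{proof}
Suppose that $G$ is not Kazhdan. Take a separable representation $(\pi,H)$ with no invariant vectors and an asymptotically invariant sequence of unit vectors $(\xi_k)$. The natural representation of $W$ on $L^2([0,1],H)$ has no invariant vectors, because already the constant maps in $L$ have none. By dominated convergence, the constant functions $\xi_k$ are asymptotically invariant under $W$. So $W$ is not Kazhdan.

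Suppose that $G$ is Kazhdan. Take $\mu$ as in Theorem~\ref{thm:main}\eqref{i:measure} for $\epsilon=1/2$, and let $f\in L$ have law $\mu$. Let $\sigma$ be a representation of $W$ with no invariant vectors. We claim that
\begin{equation}\label{eq:rando}
|\ip{f\eta,\eta}|\leq\norm\eta^2/2\qquad\text{for every $\Aut(\lambda)$-invariant vector $\eta$.}
\end{equation}

For $N$ a power of $2$, identify $G^N$ with the subgroup of $L$ of maps that are constant on the dyadic intervals of length $1/N$. Let $P_N$ be the projection onto the $G^N$-invariant vectors. The operator $\sigma(\mu^{\otimes N})$ is the product of the $N$ commuting averaging operators of the factors. Decompose the space according to the $N$ commuting projections onto the invariant vectors of the factors. On each piece other than the range of $P_N$, one of the averaging operators has norm at most $1/2$. Thus $\norm{\sigma(\mu^{\otimes N})-P_N}\leq1/2$.

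The union of the $G^N$ is dense in $L$, so $P_N\eta$ tends to the projection of $\eta$ onto the $L$-invariant vectors. As $L$ is normal, this projection is $W$-invariant, hence zero. Writing $\varphi(h)=\ip{h\eta,\eta}$, we obtain
$$\limsup_N\Big|\int\varphi\,d\mu^{\otimes N}\Big|\leq\norm\eta^2/2.$$

On the other hand, let $g_1,g_2,\dots$ be independent with law $\mu$, and let $h_N=(g_1,\dots,g_N)\in L$. Almost surely, the law of the map $h_N$, which is an empirical measure, converges weakly to $\mu$. In that case, suitable $\Aut(\lambda)$-conjugates of the $h_N$ converge to $f$ in measure. Indeed, cover most of the mass of $\mu$ by finitely many disjoint sets of small diameter with $\mu$-null boundary, and match their preimages under $h_N$ and $f$ up to small measure. Since $\varphi$ is continuous and invariant under these conjugations, $\varphi(h_N)\to\varphi(f)$ almost surely. So $\int\varphi\,d\mu^{\otimes N}\to\varphi(f)$, which proves \eqref{eq:rando}.

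Finally, suppose that $Q_0\cup\set f$ moves a unit vector $\xi$ by at most $\delta$. The projection $\eta$ of $\xi$ onto the $\Aut(\lambda)$-invariant vectors satisfies $\norm{\xi-\eta}\leq\delta/\kappa$. By \eqref{eq:rando},
$$1-\delta/\kappa\leq\norm\eta\leq\norm{f\eta-\eta}\leq\delta+2\delta/\kappa.$$
Hence $\delta\geq\kappa/(\kappa+3)$, and $Q_0\cup\set f$ is a Kazhdan set for $W$.
\end{proof}

\noindent\hrulefill

\end{document}
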